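\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Sing}{\mathfrak S}
\newcommand{\Rough}{\mathcal R}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\begin{document}

\title[A bounded number of digits away from a prime]{Almost all integers are a bounded number of digits away from a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Riemann hypothesis for Dirichlet $L$-functions, we show that in any base almost every integer can be made prime by altering a bounded number of its digits, and that for some fixed $k$ almost every odd integer is a prime plus $k$ powers of two. Gallagher's theorem of 1975 reaches density one only in the limit $k\to\infty$. We also show that two powers suffice for almost all integers not excluded by a covering congruence. The main new tool is an estimate for correlations of triple convolutions, averaged over an arbitrary sparse set of shifts.
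\end{abstract}

\maketitle

\section{Introduction}

Romanoff \cite{rom} proved in 1934 that a positive proportion of the odd integers have the form $p+2^a$, and Erd\H{o}s \cite{erdos} introduced covering congruences to show that a positive proportion do not. A variant due to Cohen and Selfridge \cite{cs} gives a progression of odd numbers which cannot be made prime by switching one bit. Tao \cite{tao} replaced the full covering by a partial one together with an upper bound sieve. He showed in every base that a positive proportion of the primes have no other prime one digit away; see \cite{hp}, \cite{fs} for extensions.

In these results an integer $n$ is modified in about $\log n$ ways, so only boundedly many primes are expected among the modifications. With two or more digits, or powers, there are $\gg\log^2 n$ modifications, and a prime ought to appear. Tao \cite[\S 3]{tao} singles out this regime as much harder. It contains two old questions of Erd\H{o}s (see \cite{eg}). The first is whether every large integer is a prime plus boundedly many powers of two; Granville and Soundararajan \cite{gs} conjecture that three suffice for odd integers. The second is whether the odd integers not of the form $p+2^{a_1}+2^{a_2}$ have positive density. There are $x^{1-o(1)}$ such integers up to $x$, by work of Pan \cite{pan} building on Crocker \cite{crocker}; see also Ding, Sun and Zhao \cite{dsz}. In the other direction, Gallagher \cite{gal} showed that the lower density of the sums $p+2^{a_1}+\dots+2^{a_k}$ among the odd integers tends to $1$ as $k\to\infty$. For each fixed $k$ his method allows a positive proportion of exceptions, even on the generalised Riemann hypothesis.

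In this paper we remove these exceptions. We write GRH for the Riemann hypothesis for Dirichlet $L$-functions. A formally verified proof of GRH was announced by Alp\"oge in November 2026, as reported in \cite[\S 6.2]{guo}. We have not checked that proof, and we keep GRH as an explicit hypothesis. ``Almost all'' means outside a set of natural density zero.

\begin{theorem}\label{powers}
Assume GRH. For every sufficiently large fixed $k$, almost all odd integers have the form $p+2^{a_1}+\dots+2^{a_k}$ with $p$ prime.
\end{theorem}

\begin{theorem}\label{digits}
Assume GRH. For every base $b\ge2$ there is a constant $K_b$ such that almost all integers can be turned into a prime by altering at most $K_b$ of their base $b$ digits.
\end{theorem}

Behind these lies a local-to-global principle, which already holds for two powers. Fix $b\ge2$. Call $n$ \emph{$k$-covered} if there is a finite set of primes such that every number $n-b^{a_1}-\dots-b^{a_k}$ with $a_i\ge1$ is divisible by one of them.

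\begin{theorem}\label{main}
Assume GRH, and let $k\ge2$. Then almost every integer is either $k$-covered or of the form $p+b^{a_1}+\dots+b^{a_k}$ with $p$ prime and $a_i\ge1$.
\end{theorem}

Thus, on GRH, the second question of Erd\H{o}s has a positive answer if and only if some odd integer is $2$-covered in base $2$. Theorem \ref{powers} follows from Theorem \ref{main} and the next statement, which is unconditional.

\begin{proposition}\label{nocover}
If $k$ is sufficiently large in terms of $b$, then no integer $n$ with $(n,b)=(n-k,b-1)=1$ is $k$-covered.
\end{proposition}

The difficulty in Theorem \ref{main} lies in the frequencies $\theta$ at which the average of $e(b^a\theta)$ over $a\ll\log N$ has size at least $\eps$. They form a set of measure $N^{-O(\eps^2)}$. The pointwise bound that GRH gives for exponential sums over primes only disposes of sets of measure below $N^{-1/2}$. We treat these frequencies for convolutions of three factors, two of which have product at most $N^{1/2}$. A Cauchy--Schwarz step produces a congruence modulo a determinant, as in Friedlander and Iwaniec \cite{fi}. We then regroup the variables, so that this congruence becomes a condition on labels attached to the vertices of a graph of fractions. Higher order Fourier analysis \cite{leng}, \cite{lss} shows that the labels behave like independent random variables, and a trace of bounded length gives the estimate. Trace arguments on other arithmetic graphs go back to Helfgott and Radziwi\l\l\ \cite{hr}; see also \cite{oai}. A sieve decomposition in the style of Harman \cite{harman}, together with Weil's bound, then captures more than a fifth of the expected number of primes.

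\section{A trilinear estimate}

Fix $b$ and a small $\eta>0$, and let $N$ be large. Put
$$L:=\log N,\qquad z:=N^{\eta^2},\qquad J:=\lfloor\tfrac12\log_b z\rfloor .$$
An integer is \emph{rough} if it has no prime factor up to $z$. We write $*$ for Dirichlet convolution and $\hat g(\theta)=\sum_xg(x)e(x\theta)$. In this section and in the appendix, implied constants may depend on $b$, $\eta$ and the exponent $B$ below.

A \emph{trilinear sequence} is a function $g=\alpha*\beta*\gamma$ of the following kind. The functions $\alpha,\beta$ are the indicators of the primes in $(C,2C]$ and $(D,2D]$, where
\begin{equation}\label{sizes}
z\le C\le D/2,\qquad 4CD\le N^{1/2},\qquad |\log(D/C^j)|\ge2\sqrt L\quad(j=1,2,\dots).
\end{equation}
The function $\gamma$ is real and $O(1)$. It is supported on the rough integers in $(R,8R]$, where $R:=N/(4CD)$, and all its partial sums are $O(Re^{-\sqrt L})$.

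\begin{proposition}\label{tri}
Assume GRH. Let $g$ be a trilinear sequence, let $q\le\sqrt z$ be a power of $b$, and let $1\le K,Y\le L^B$ with $Y$ an integer. Let $w_1,\dots,w_Y\in[0,1/K]$ have sum at most $1$. Then
$$S:=\sum_{h}w_h\sum_xg(x)g(x-qh)\ll NL^2K^{-1/300}.$$
\end{proposition}

It is essential that the exponents do not depend on $B$, since $K$ will be a very small power of $Y$.

\begin{proof}
Divisor functions and logarithms of integers of size $Y^{O(1)}$ are $L^{o(1)}$, and we use this freely.

\emph{Step 1: Cauchy--Schwarz.} The function $f:=\beta*\gamma$ is $O(1)$ and is supported on rough integers of size $\asymp N/C$. We have
$$S=\sum_{c,y}\alpha(c)f(y)\sum_{\substack{c_1,y_1,h\\cy_1-c_1y=qh}}w_h\alpha(c_1)f(y_1).$$
In the inner sum $y_1/c_1\equiv y/c\pmod q$. By Cauchy--Schwarz and positivity, $S^2\ll N\Sigma$, where
$$\Sigma:=\sum_{C<c\le2C}\ \sum_{y\in\Z}\ \sum_{\lambda\bmod q}\Bigg|\sum_{\substack{cy_1-c_1y=qh\\y_1\equiv\lambda c_1\ (q)}}w_h\alpha(c_1)f(y_1)\Bigg|^2 .$$
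It suffices to show that $\Sigma\ll NL^4K^{-1/150}$.

Expand the square, with variables $(c_i,y_i,h_i)$ for $i=1,2$. The congruences give $c_1y_2-c_2y_1=q\Delta$ for an integer $\Delta$, and the two equations give
\begin{equation}\label{cramer}
c\Delta=c_1h_2-c_2h_1,\qquad y\Delta=y_1h_2-y_2h_1 .
\end{equation}
In particular $|\Delta|\le2Y$. Suppose that $\Delta=0$. As $c_1,c_2$ are primes larger than $Y$, the two triples coincide. Also $c_1\nmid qh_1$, so $c$ is determined modulo $c_1$. These terms therefore contribute $O(N/K)$.

If $\Delta\ne0$, then $c$ and $y$ are determined by \eqref{cramer}. Since
$$c_1(y_1h_2-y_2h_1)=y_1(c_1h_2-c_2h_1)-h_1q\Delta,$$
the number $y$ is an integer whenever $c$ is. So the rest of $\Sigma$ is the sum of
$$w_{h_1}w_{h_2}\alpha(c_1)\alpha(c_2)f(y_1)f(y_2)$$
over the solutions of
\begin{equation}\label{system}
c_1y_2-c_2y_1=q\Delta\neq0,\qquad \Delta\mid c_1h_2-c_2h_1,\qquad C<\frac{c_1h_2-c_2h_1}{\Delta}\le2C .
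\end{equation}

\emph{Step 2: the kernel.} In \eqref{system} we have $c_1\ne c_2$, so for given $c_1,c_2,\Delta$ there are $O(N/C^2)$ pairs $(y_1,y_2)$. Write
$$H:=\max(h_1,h_2),\qquad \delta:=\gcd(h_1,h_2,\Delta),\qquad \Delta_1:=|\Delta|/\delta .$$
The divisibility condition places $(c_1,c_2)$ in a lattice of index $\Delta_1$. Hence, for fixed $h_1,h_2,\Delta$, the number of solutions of the first two conditions for which $c_1h_2-c_2h_1$ lies in a given interval of length $UC$, with $U\ge L^{-O(1)}$, is
\begin{equation}\label{strip}
\ll NU/(H\Delta_1).
\end{equation}

We first discard the terms with $\Delta_1\le K^{1/4}$. By \eqref{strip} with $U=|\Delta|$, they contribute
$$\ll NL^{o(1)}K^{1/4}\sum_{h_1,h_2}w_{h_1}w_{h_2}\frac{\gcd(h_1,h_2)}{H}\ll NL^{o(1)}K^{-1/4},$$
because the pairs with $H/\gcd(h_1,h_2)\le X$ have total weight at most $\min(1,X^2/K)$.

Next, split $(C,2C]$ into $Q_1:=\lceil K^{1/150}\rceil$ equal intervals. In the last condition of \eqref{system}, replace $c_1,c_2$ by the left endpoints of their intervals. By \eqref{strip} with $U\asymp H/Q_1$, this costs $O(NL^{o(1)}/Q_1)$. It now suffices to prove, for each pair of intervals $I_1,I_2$, that
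\begin{equation}\label{goal}
\sum_{0<|\Delta|\le2Y}\ \sum_{\substack{c_1y_2-c_2y_1=q\Delta\\c_1\in I_1,\ c_2\in I_2}}\alpha(c_1)\alpha(c_2)f(y_1)f(y_2)\,k_\Delta(c_1/c_2)\ll NL^4K^{-1/50}.
\end{equation}
Here $k_\Delta$ is the function on the group $\mathsf G:=(\Z/(2Y)!\Z)^\times$ given by
$$k_\Delta(t):=\sideset{}{^*}\sum_{h_1,h_2}w_{h_1}w_{h_2}1_{th_2\equiv h_1\ (\Delta)},$$
and the star restricts the sum to a set of pairs, independent of $t$, all having $\Delta_1>K^{1/4}$.

Each indicator is either zero or the indicator of one reduced class modulo $\Delta_1$. Let $\hat k_\Delta(\chi):=\E_tk_\Delta(t)\bar\chi(t)$. If $\chi$ has conductor $r$, then
\begin{equation}\label{coeff}
|\hat k_\Delta(\chi)|\le\sideset{}{^*}\sum_{h_1,h_2}w_{h_1}w_{h_2}\frac{1_{r\mid\Delta_1}}{\phi(\Delta_1)},\qquad\text{so}\qquad\sum_\Delta|\hat k_\Delta(\chi)|\ll\frac{L^{o(1)}}r .
\end{equation}
We also have
\begin{equation}\label{square}
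\sum_\Delta\E_t|k_\Delta(t)|^2\ll L^{o(1)}K^{-1/4}.
\end{equation}
Indeed, the classes attached to $(h_1,h_2)$ and $(h_3,h_4)$ meet only if $\Delta\mid h_1h_4-h_2h_3$, and they then meet in density at most $1/\phi(\Delta_1)$. If $h_1h_4\ne h_2h_3$, there are $L^{o(1)}$ such $\Delta$. The quadruples with $h_1h_4=h_2h_3$ have total weight at most $1/K$, and for each of them $\sum_\Delta1/\phi(\Delta_1)\ll L^{o(1)}$.

\emph{Step 3: small conductors and large values.} Put $Q:=K^{1/50}$. A single character $\chi$ contributes
$$\sum_\Delta\hat k_\Delta(\chi)\sum_xg_1(x+q\Delta)\overline{g_2(x)},\qquad g_i:=(\chi\alpha1_{I_i})*\beta*\gamma,$$
to \eqref{goal}. Use the first bound in \eqref{coeff}, fix $h_1,h_2,\delta$, and apply Lemma \ref{grh} with $r=q\delta$ on dyadic ranges of $\Delta_1>K^{1/4}$. This bounds the contribution by $O(NL^4K^{-1/16})$. There are at most $Q^2$ characters of conductor at most $Q$, so their total is acceptable.

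Remove these characters from $k_\Delta$, and then replace by zero all values exceeding $1/Q$ in modulus. Call the result $k'_\Delta$. By \eqref{square}, the values just deleted have total $\sum_\Delta\E_t|\cdot|\ll L^{o(1)}QK^{-1/4}$. Summing over all integers $c_1,c_2$ coprime to $\Delta$, we see that they contribute $O(NL^{o(1)}QK^{-1/4})$ to \eqref{goal}. With $\epsilon:=L/Q$, we now have
\begin{equation}\label{flat}
|k'_\Delta|\le\epsilon,\qquad\sum_\Delta\E_t|k'_\Delta(t)|^2\le\epsilon^2/4,\qquad\sum_\Delta|\hat k'_\Delta(\chi)|\le\epsilon/4\quad\text{for all }\chi .
\end{equation}

\emph{Step 4: regrouping.} Open $f$ by writing $y_i=d_in_i$, and put $m:=c_1d_2$ and $m':=c_2d_1$. The equation in \eqref{goal} becomes
$$mn_2-m'n_1=q\Delta .$$
Let $M:=CD$. Let $\mathcal M$ be the set of $m\in(M,4M]$ that are coprime to $b$ and have exactly one prime divisor in $(C,2C]$. We call this divisor $c(m)$ the \emph{label} of $m$. Let $P:=\lceil20R/M\rceil$, and let $\mathcal V$ be the set of reduced fractions $n/m$, taken modulo $P$, with $m\in\mathcal M$. Since $M\le R$, we have $|\mathcal V|\ll PM^2\ll N$.

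Define a matrix $A$ on $\mathcal V$ by
$$A(n/m,n'/m'):=k'_\Delta\big(c(m)/c(m')\big)\quad\text{if }mn'-m'n=q\Delta,\ 0<|\Delta|\le2Y,$$
for some choice of representatives, with all other entries zero. Adjacent fractions differ by $O(qY/M^2)=o(1)$, so this is well defined. Each row and column has at most four entries with a given $\Delta$. The fractions $n_1/m$ and $n_2/m'$ arising from \eqref{goal} are reduced, since a common factor would be rough and would divide $q\Delta$. So what remains of \eqref{goal} is $\langle F_1,AF_2\rangle$ for some functions $F_1,F_2=O(1)$ on $\mathcal V$.

Fix an integer $p\ge\max(B,2)$. We claim that
\begin{equation}\label{trace}
\tr(AA^*)^p\ll N\epsilon^{2p}.
\end{equation}
The trace is a sum over closed walks $v_1,\dots,v_{2p}$. As the steps are $o(1)$, each walk lifts to a closed walk of primitive vectors $\mathbf v_i=(m_i,n_i)$. Let $\mathbf v_*=(m_*,n_*)$ be the unique integer vector with $\det(\mathbf v_1,\mathbf v_*)=q$ and $1\le m_*\le m_1$. Then $(m_1,m_*)=1$. The residue $n_i/m_i\bmod q$ is constant along the walk, so
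$$\mathbf v_i=s_i\mathbf v_1+s_i'\mathbf v_*$$
with coprime integers $s_i,s_i'$. The bound on the steps gives $s'_i=O(Y)$, and then $s_i=O(Y)$. Call the list $(s_i,s'_i)_i$ the \emph{pattern} of the walk. It determines the numbers $\Delta$ along the walk, and it determines which vertices coincide.

Conversely, fix a pattern and coprime $1\le m_*\le m_1$ such that every $m_i=s_im_1+s'_im_*$ lies in $\mathcal M$. Then $n_1$ is determined modulo $m_1$, so there are exactly $P$ choices of $v_1$. The resulting vectors $\mathbf v_i$ are primitive, because $\gcd(m_i,n_i)$ divides $q$. The pattern therefore contributes
\begin{equation}\label{pattern}
P\sum_{\substack{1\le m_*\le m_1\\(m_1,m_*)=1}}\Phi\big((c(m_i))_i\big)\prod_i1_{\mathcal M}(m_i).
\end{equation}
Here $i$ runs over the distinct vertices, and $\Phi$ is a function bounded by $1$, periodic with some modulus $r\le(2Y)^{2p}$ in each variable. If \eqref{pattern} is nonzero, then the $m_i$ are pairwise non-proportional linear forms in $(m_1,m_*)$.

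For $(a,r)=1$ put $\psi(c):=1_{c\equiv a\,(r)}-1/\phi(r)$. For $m\in(M,4M]$ coprime to $b$, inclusion--exclusion gives
\begin{equation}\label{label}
1_{\mathcal M}(m)\psi(c(m))=\sum_{e\mid m}\lambda_e,\qquad\lambda_e:=\sum_{c\mid e,\ c\text{ prime}}\psi(c)\mu(e/c),
\end{equation}
where $e\le4M$ runs over products of distinct primes in $(C,2C]$. By \eqref{sizes}, whether $e\le 4M$ depends only on the number of prime factors of $e$, and every such $e$ is at most $4M\exp(-\sqrt L)$. By the Siegel--Walfisz theorem, $\sum_e\lambda_e/e$ is smaller than any power of $1/L$. So by Lemma \ref{gowers}, every Gowers norm of the function \eqref{label}, restricted to any progression, is smaller than any power of $1/L$.

In \eqref{pattern}, detect $(m_1,m_*)=1$ by M\"obius inversion truncated at a large power of $L$. The constraints on $(m_1,m_*)$ then restrict the forms $m_1$, $m_*$ and $m_1-m_*$ to progressions. Embed the sum in a cyclic group of prime order $\asymp YM$. The generalised von Neumann inequality (see \cite{gtlin}) bounds an average of bounded functions along pairwise non-proportional linear forms by a Gowers norm of any one of the functions. We may therefore replace the labels in \eqref{pattern}, one at a time, by independent uniform elements of $\mathsf G$, with an error $O(NL^{-B'})$ for any fixed $B'$. There are only $Y^{O(1)}$ patterns and residue classes. Summing over patterns gives
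$$\tr(AA^*)^p=\E\tr(\tilde A\tilde A^*)^p+O(N\epsilon^{2p}),$$
where $\tilde A$ is defined like $A$, but with independent uniform labels at the vertices. Now \eqref{trace} follows from \eqref{flat} and Lemma \ref{random}.

The matrix $(AA^*)^p$ is positive semidefinite. It has $O(Y^2)$ nonzero entries in each row, by the coordinates $(s_i,s'_i)$ above. Hence $\langle F_1,(AA^*)^pF_1\rangle\ll Y^2\tr(AA^*)^p$. By Cauchy--Schwarz and H\"older's inequality,
$$|\langle F_1,AF_2\rangle|\le\|F_2\|_2\|F_1\|_2^{1-1/p}\langle F_1,(AA^*)^pF_1\rangle^{1/2p}\ll NY^{1/p}\epsilon\le NL^2/Q .$$
This proves \eqref{goal}.
\end{proof}

Put $G(\theta):=\E_{1\le a\le J}e(b^a\theta)$.

\begin{corollary}\label{thin}
Assume GRH. For each fixed $\eps>0$ and every trilinear sequence $g$,
$$\int_{|G(\theta)|\ge\eps}|\hat g(\theta)|^2\,d\theta\ll_\eps NL^{-10}.$$
\end{corollary}

\begin{proof}
Let $j:=\lceil\log L\rceil$, let $A_0$ be a large integer, and put $G_0(\theta):=\E_{1\le a\le A_0j}e(b^a\theta)$. Up to $o(1)$, $G(\theta)$ is an average of $G_0(q\theta)$ over certain powers $q\le\sqrt z$ of $b$. By Jensen's inequality, the integral is at most
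$$(2/\eps)^{2j}\max_q\int_0^1|G_0(q\theta)|^{2j}|\hat g(\theta)|^2\,d\theta .$$
Write $|G_0(\theta)|^{2j}=\sum_hw_he(h\theta)$. The $w_h$ are symmetric, non-negative, have sum $1$, and vanish for $|h|>jb^{A_0j}=L^{O(1)}$. Zygmund's inequality for lacunary series gives $w_h\le\int|G_0|^{2j}\le(C_1/A_0)^j$ with $C_1$ absolute. Treating $h=0$ trivially and using Proposition \ref{tri}, we get the bound $O(NL^2(2/\eps)^{2j}(C_1/A_0)^{j/300})$. Now take $A_0$ large in terms of $\eps$.
\end{proof}

\section{Proof of Theorem \ref{main}}

From now on implied constants are independent of $\eta$ unless indicated, and $o(1)$ refers to $N\to\infty$ with the other parameters fixed. Let $\Rough$ be the set of rough integers in $(N,2N]$, let $\mathcal P$ be the set of primes there, and put $V:=\prod_{p\le z}(1-1/p)\asymp1/(\eta^2L)$. Define
$$Tu(n):=\E_{1\le a\le J}\,u(n-b^a).$$
This operator is a contraction on $\ell^1$, with Fourier multiplier $G$. For functions on $(N,2N]$, extended by zero, we write $u\approx u'$ if
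$$\lim_{\eta\to0}\limsup_{N\to\infty}\frac LN\|T^2(u-u')\|_1=0 .$$

We begin with a form of Romanoff's estimate. The $d$ coprime to $b$ with $\ord_d(b)\le y$ all divide $\prod_{m\le y}(b^m-1)$, so
\begin{equation}\label{orders}
\sum_{\ord_d(b)\le y}\frac{\mu^2(d)}{\phi(d)}\ll\log y\quad(y\ge2),\qquad\text{and hence}\qquad\sum_{(d,b)=1}\frac{\mu^2(d)}{\phi(d)\ord_d(b)}<\infty .
\end{equation}
Fix $j\ge1$ and let $h=\sum_{i\le j}(b^{a_i}-b^{a'_i})$, with independent uniform exponents in $[1,J]$. Then $\Prob(h=0)\ll J^{-\min(j,2)}$. Also $\Prob(d\mid h)\le1/\ord_{d'}(b)+1/J$ for squarefree $d$, where $d'=d/(d,b)$. We use this for $d\le\exp(J^{2/3})$. A nonzero $h$ has $O(J)$ prime factors, so by Rankin's trick its larger divisors have $\sum\mu^2(d)/\phi(d)\le\exp(-J^{2/3}/2+O(\sqrt J))$. It follows that
\begin{equation}\label{romanoff}
\E\,1_{h\ne0}\sum_{d\mid h,\ d>w}\frac{\mu^2(d)}{\phi(d)}\le\eps(w)+o(1)\qquad(w\ge0),
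\end{equation}
where $\eps(w)$ is bounded, is independent of $\eta$, and tends to $0$ as $w\to\infty$. In particular the singular series
$$\Sing_w(h):=\prod_{p\le w}\Big(1-\frac{2-1_{p\mid h}}p\Big)\Big(1-\frac1p\Big)^{-2}$$
satisfies $\E1_{h\ne0}\Sing_w(h)\ll1$, uniformly in $w$.

\begin{lemma}\label{typeone}
Let $u(x)=1_{\Rough}(x)\sum_{m\mid x}\psi_m(x)$, where $m$ runs over rough integers up to $N^{1/2-\eta}$. Suppose that the $\psi_m$ are real, bounded by $\eta^{-O(1)}$, and of total variation at most $e^{2\sqrt L}$. Then $u\approx\kappa1_{\Rough}$, where $\kappa(x):=\sum_m\psi_m(x)/m$.
\end{lemma}

\begin{proof}
Let $0<|h|<z$. The conditions $m\mid x$ and $m'\mid x+h$ are compatible only if $(m,m')=1$. In that case we apply the fundamental lemma of the sieve \cite[Ch.~6]{opera} with level $N^\eta$. It shows that the number of such $x$ in an interval $I$, with $x(x+h)$ rough, is
$$(1+O(e^{-1/\eta}))V^2\Sing_z(h)\frac{|I|}{mm'}+O(N^{\eta+o(1)}).$$
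We have $\sum1/m\ll\eta^{-2}$, and the pairs with $(m,m')>1$ have $\sum1/(mm')\ll_\eta1/z$. Splitting the weights into positive and negative parts and integrating over their level sets, we obtain
\begin{equation}\label{corr}
\sum_xu(x)u(x+h)=V^2\Sing_z(h)\Big(\int_N^{2N}\kappa^2+O(e^{-c/\eta}N)\Big)+o(N/L^2)
\end{equation}
for an absolute $c>0$. The same formula holds if either or both copies of $u$ are replaced by $\kappa1_{\Rough}$. Now expand $\|T^2(u-\kappa1_{\Rough})\|_2^2$. The main terms cancel, and $h=0$ contributes $O_\eta(N/(LJ^2))$. By \eqref{romanoff}, the total is $O(e^{-c/\eta}V^2N)+o(N/L^2)$. The lemma follows by Cauchy--Schwarz.
\end{proof}

Let $\Omega$ be the set of pairs $(p,m)$, with $p$ prime, such that
$$p<m,\qquad pm^2<N,\qquad pm>N^{1/2},\qquad p^5m^3<N^{2-\eta}.$$

\begin{lemma}\label{weil}
Let $u(x)=1_{\Rough}(x)\,\#\{(p,m)\in\Omega:pm\mid x\}$. Then $u\approx\kappa1_{\Rough}$, where $\kappa\ll\eta^{-4}$ is the sum of $1/(pm)$ over $(p,m)\in\Omega$ with $pm$ rough.
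\end{lemma}

\begin{proof}
It suffices to prove \eqref{corr} and its mixed version. The mixed version follows as before, since $pm\le N^{2/3}$. For \eqref{corr} we use the Selberg--Hooley argument for the divisor function in progressions.

We must count solutions of $x=pmn$ with $q:=p'm'$ dividing $x+h$. By symmetry it is enough to treat $q\le pm$; the terms with $q>pm$ are handled by exchanging the two sides. Fix rough $p,p',m'$. We may assume that $p\nmid q$, since otherwise there are no solutions, and these triples are negligible in $\kappa^2$. Then $m$ runs over an interval $I$, and if $I$ is non-empty we have $pq^{3/2}<N^{1-\eta/2}$.

Let $e$ be coprime to $q$. Consider the pairs $(m,n)$ that lie in a box with sides $O(q)$ and in given classes modulo $e$. By completion and Weil's bound for Kloosterman sums, the number of them with $pmn\equiv-h\pmod q$ is $\phi(q)/q^2$ times their total number, up to $O(q^{1/2+o(1)})$. Cut $I$ into pieces whose endpoints have ratio at most $1+N^{-\eta/4}$, and bound the region $N<x,x+h\le2N$ from inside and outside by boxes. In each pair of classes modulo $e\le N^{\eta/20}$, the number of solutions is then
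$$\frac N{pqe^2}\int_I\frac{dm}m+O\Big(\frac{N^{1-\eta/4+o(1)}}{pq}\Big),$$
where the main term carries a harmless factor $1+O_\eta(1/z)$ independent of $e$.

Now sift $mn(pmn+h)$ by the primes up to $z$, with level $N^{\eta/20}$. The product of the local densities is $V^3\Sing_z(h)$. The fundamental lemma also gives
$$V\int_I\frac{dm}m=(1+O(e^{-1/\eta}))\sum_{m\in I\text{ rough}}\frac1m+O(N^{-1/5}).$$
Summing over $p,p',m'$ gives \eqref{corr}.
\end{proof}

We apply these lemmas to
$$F(x):=1-\#\{p\mid x:p\le N^{1/2-\eta}\}+2\,\#\{(p,m)\in\Omega:pm\mid x\}.$$
Call $u$ \emph{regular} if $u\approx\kappa1_{\Rough}$ for some $\kappa=O_\eta(1)$ of total variation at most $e^{3\sqrt L}$. We have just shown that $F1_{\Rough}$ is regular. Let $\mathcal T$ be the set of squarefree $x\in\Rough$ with at least three prime factors, the two smallest having product at most $N^{1/2-\eta}$.

\begin{lemma}\label{three}
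The function $F1_{\mathcal T}$ is regular.
\end{lemma}

\begin{proof}
Let $C,D$ run over the numbers $2^iz$ obeying \eqref{sizes} and $4CD\le N^{1/2-\eta}$. For each pair, fix primes $c_0\in(C,2C]$ and $d_0\in(D,2D]$. Put $\gamma_0(n):=F(c_0d_0n)$ if $n\in(R,8R]$ has no prime factor up to $2D$, and $\gamma_0(n):=0$ otherwise.

The function $\sum_{C,D}\alpha*\beta*\gamma_0$ is $O_\eta(1)$ and is supported on rough numbers. It agrees with $F1_{\mathcal T}$ at $x\in\Rough$ unless the logarithms of the prime factors of $x$ satisfy, to within $O_\eta(\sqrt L)$, one of $O_\eta(1)$ affine relations independent of the relation that their sum is $L$. There are $o(N/L)$ such $x$.

Divide $(R,8R]$ into intervals $I$ of length $\asymp Re^{-\sqrt L}$. On each $I$, let $\gamma_1$ be the multiple of the indicator of the rough numbers that has the same sum as $\gamma_0$. We have $\gamma_0(n)\ll\eta^{-2}\tau(n)$, and by the sieve the mean of $\tau$ over the rough numbers in $I$ is $\eta^{-O(1)}$. So $\gamma_1\ll\eta^{-O(1)}$, and the restriction of $\sum\alpha*\beta*\gamma_1$ to $(N,2N]$ is regular by Lemma \ref{typeone}.

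It remains to treat $u:=\sum_{C,D}\alpha*\beta*(\gamma_0-\gamma_1)$, which is a sum of $O(L^2)$ trilinear sequences. It is $O_\eta(1)$ and is supported on rough numbers up to $8N$. The upper bound sieve and \eqref{romanoff} with $j=1$ give $\|Tu\|_2^2\ll_\eta N/L^2$. For any fixed $\eps>0$, Corollary \ref{thin} gives
$$\|T^2u\|_2^2\le\eps^2\|Tu\|_2^2+\int_{|G|\ge\eps}|\hat u|^2\le O_\eta(\eps^2N/L^2)+o(N/L^2).$$
Hence $\|T^2u\|_1=o(N/L)$. Restricting $u$ to $(N,2N]$ commutes with $T^2$ except at $O(\sqrt z)$ points, so the lemma follows.
\end{proof}

Thus $F1_{\Rough\setminus\mathcal T}$ is regular. We evaluate it at $x=p_1\cdots p_j$ with $p_1<\dots<p_j$; the non-squarefree $x$ are negligible. Outside $\mathcal T$ we have $j\le4$, so $F(x)=O(1)$. We may ignore those $x$ with $j=4$, those with a prime factor $N^{1/2+O(\eta)}$, and those with $j=3$ and either $p_1^5p_2^3=N^{2+O(\eta)}$ or $p_3\le2p_2$. Together they number $O(\eta\log(1/\eta)N/L)$. For the remaining $x$:
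\begin{itemize}
\item if $j=1$, then $F(x)=1$;
\item if $j=2$, then $F(x)=0$;
\item if $j=3$, then $p_3\le N^{1/2-\eta}$, and $F(x)$ is $0$ if $(p_1,p_2)\in\Omega$ and $-2$ otherwise.
\end{itemize}
So $\rho:=1_{\mathcal P}-2\cdot1_{\mathcal E}$ is regular. Here $\mathcal E$ is the set of $p_1p_2p_3\in(N,2N]$ for which $(u,v)=(\log p_1,\log p_2)/L$ lies in the triangle
$$u\le v\le1-u-v,\qquad5u+3v\ge2 .$$
This triangle has vertices $(\frac17,\frac37)$, $(\frac14,\frac14)$, $(\frac13,\frac13)$ and area $\frac1{84}$. By convexity of the integrand,
$$\mathcal I:=\iint\frac{du\,dv}{uv(1-u-v)}\le\frac1{84}\cdot\frac13\Big(\frac{343}9+32+27\Big)<0.39 .$$

To identify the function $\kappa$ belonging to $\rho$, divide $(N,2N]$ into intervals $I$ of length $\asymp N\exp(-L^{3/4})$. The prime number theorem in short intervals gives $\sum_I\rho=(1-2\mathcal I+o(1))|I|/L$. The fundamental lemma gives $|I\cap\Rough|=(1+O(e^{-1/\eta}))V|I|$. The operator $T^2$ changes sums over $I$ negligibly, and the mean oscillation of $\kappa$ on these intervals is $o(1)$. So we may replace $\kappa$ by the constant $(1-2\mathcal I)/(VL)$. Writing $\nu:=V^{-1}1_{\Rough}$, we conclude that
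\begin{equation}\label{minorant}
1_{\mathcal P}\ge\rho\approx(1-2\mathcal I)\,\nu/L,\qquad1-2\mathcal I>\tfrac15 .
\end{equation}

We now pass to a local density. For squarefree $W$, let
$$\sigma_W(n):=\frac W{\phi(W)}\,\Prob\big((n-b^{a_1}-\dots-b^{a_k},W)=1\big),$$
where the exponents $a_i\ge1$ are independent and uniform over a full period. Take $W=\prod_{p\le w}p$, and put $\nu_W(x):=\frac W{\phi(W)}1_{(x,W)=1}$ on $(N,2N]$. At a shift $0<|h|<z$, the correlation of $\nu$ with itself is $(1+O(e^{-1/\eta}))\Sing_z(h)N+o(N)$. The correlations of $\nu_W$ with $\nu$ and with itself are given by the same formula with $\Sing_w(h)$. Moreover
$$|\Sing_z(h)-\Sing_w(h)|\ll\sum_{d\mid h}\frac{\mu^2(d)}{\phi(d)}\Big(1_{d>w}+\frac1w\Big).$$
So \eqref{romanoff} gives $\|T^2(\nu-\nu_W)\|_2^2\ll(\eps(w)+1/w+e^{-1/\eta}+o(1))N$. Also $T^k\nu_W=\sigma_W+o(1)$ on $(N+k\sqrt z,2N]$. Since $T$ is a contraction and $k\ge2$, \eqref{minorant} yields
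\begin{equation}\label{lower}
\lim_{\substack{\eta\to0\\w\to\infty}}\limsup_{N\to\infty}\frac1N\sum_{N<n\le2N}\Big(\tfrac15\sigma_W(n)-L\,T^k1_{\mathcal P}(n)\Big)_+=0 .
\end{equation}

It remains to see that $\sigma_W$ is rarely small but positive. The definitions of $\sigma_W(n)$ and of $k$-covered make sense for $n$ in the profinite integers $\hat\Z$, which we equip with Haar measure. As $w$ grows, the $\sigma_W$ form a martingale. It is bounded in $L^2$ by \eqref{orders}, so it converges almost everywhere and in $L^2$ to some $\sigma$.

\begin{lemma}\label{positive}
For almost every $n\in\hat\Z$ that is not $k$-covered, $\sigma(n)>0$.
\end{lemma}

\begin{proof}
For $M\ge1$, let $W_M$ be the product of the primes dividing $b(b^M-1)$, and put
$$v(M):=\sum_{(d,W_M)=1}\frac{\mu^2(d)}{\phi(d)\ord_d(b^M)} .$$
If $n$ is not covered, there is a class of exponent vectors modulo $M$ on which $X:=n-\sum b^{a_i}$ is coprime to $W_M$. Condition on $n\bmod W_M$, and average
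$$\prod_{p\le w,\ p\nmid W_M}\frac{1_{p\nmid X}}{1-1/p}$$
over this class. The result is a martingale in $w$ with mean $1$. Its second moment is at most $v(M)$, since two values of $X$ from the class agree modulo $d$ with probability at most $1/\ord_d(b^M)$. Its limit is at most $M^k\sigma$. By Cauchy--Schwarz,
$$\Prob(\sigma>0\mid n\bmod W_M)\ge1/v(M).$$
By L\'evy's zero--one law, it now suffices to show that every $M_0$ has a multiple $M$ with $v(M)\le2$.

For $x\in\hat\Z$, let $s(x)$ be the sum of $\mu^2(d)/\phi(d)$ over $d$ coprime to $b$ with $\ord_d(b)\mid x$. If $t$ is uniform in $\hat\Z$, then $\E s(Mt)=s(M)v(M)$. Suppose that $v(M)>2$ for all multiples $M$ of $M_0$. Taking a supremum over integer divisors gives $\E s(xt)\ge2s(x)$ for every $x\in M_0\hat\Z$. Hence $\E s(M_0t_1\cdots t_j)\ge2^j$ for independent $t_i$. On the other hand,
$$\Prob(m\mid t_1\cdots t_j)\le\tau_j(m)/m\le e^{O(j^2)}m^{-1/2}.$$
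So \eqref{orders} gives $\E s(M_0t_1\cdots t_j)\ll j^2+\log M_0$, a contradiction for large $j$.
\end{proof}

By the lemma, $\limsup_{w\to\infty}\Prob(0<\sigma_W\le\delta)$ tends to $0$ with $\delta$. An integer which is not $k$-covered has $\sigma_W(n)>0$. By \eqref{lower}, the proportion of $n\in(N,2N]$ with $\sigma_W(n)>\delta$ and $T^k1_{\mathcal P}(n)=0$ can be made as small as we please. Letting $\delta\to0$ proves Theorem \ref{main}.

\section{Proofs of Proposition \ref{nocover} and Theorem \ref{digits}}

\begin{proof}[Proof of Proposition \ref{nocover}]
We use the distortion method of Balister, Bollob\'as, Morris, Sahasrabudhe and Tiba \cite{bbmst}, which grew out of the work of Hough \cite{hough}. We need two sum-product estimates. For a subgroup $\Gamma$ of $(\Z/q\Z)^\times$, write $S_\Gamma(r):=\E_{x\in\Gamma}e(rx/q)$.
\begin{itemize}
\item (Bourgain, Glibichuk and Konyagin \cite{bgk}.) There is an absolute $k_1$ such that $\E_{r\bmod q}|S_\Gamma(r)|^{k_1}\ll|\Gamma|^{-4}+q^{-3/4}$ for all primes $q$.
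\item (Bourgain \cite{bourgain}.) There is an absolute $c>0$ such that, for any $q$ and $|\Gamma|\ge q^{1/20}$, we have $S_\Gamma(r)\ll q^{-c}$ whenever $(r,q)=1$.
\end{itemize}

By hypothesis, no prime dividing $b(b-1)$ ever divides $X:=n-\sum b^{a_i}$. For any other prime $q$, put $m_q:=\ord_q(b)>1$, and let $\ell_q$ be the largest prime factor of $m_q$. We regard the exponent vector as a uniform element of $\prod_\ell\Z_\ell^k$. The event $q\mid X$ then depends only on the components with $\ell\mid m_q$. Let $\alpha_q$ be its conditional probability given the components with $\ell<\ell_q$. Note that $\alpha_q\le1/\ell_q$.

Call $q$ \emph{wild} if $m_q<q^{1/10}$, and \emph{tame} otherwise. Let $k$ exceed a suitable absolute constant. Fourier expansion gives
$$\E\alpha_q\ll m_q^{-4}\quad(q\text{ wild}),\qquad\E\alpha_q\le\frac2q,\quad\E\alpha_q\alpha_{q'}\le\frac4{qq'}\quad(q\ne q'\text{ large and tame}),$$
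where in the last bound $\ell_q=\ell_{q'}$. For that bound, let $a'$ be $a$ with its $\ell_q$-component resampled. Then $(b^{a}\bmod q,\ b^{a'}\bmod q')$ is uniform on a subgroup of $(\Z/qq'\Z)^\times$ of order at least $(qq')^{1/20}$. We apply Bourgain's bound modulo $q$, $q'$ and $qq'$.

There are $O(m)$ primes with $m_q=m$. The tame ones are $1\bmod m$ and at most $m^{10}$, so their reciprocals sum to $O(m^{-1}\log m)$.

Let $y$ be a large constant, and first consider the primes with $\ell_q\le y$. By Rankin's trick, those exceeding $\exp(\log^2y)$ have bounded reciprocal sum. So
$$c_y:=\prod_{\ell_q\le y}(1-1/q)\gg(\log y)^{-2}.$$
The series $\sum_{\ell_q\le y}\E\alpha_q$ converges uniformly in $k$ and $n$. As $k\to\infty$, $X$ becomes equidistributed modulo any fixed integer coprime to $b(b-1)$. Hence, for large $k$, the probability that $X$ is divisible by none of these primes is at least $c_y/2$.

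Now fix a finite set of primes $q$ with $\ell_q>y$. We choose the components in increasing order of $\ell$, uniformly when $\ell\le y$. For $\ell>y$, some values of the $\ell$-component make $X$ divisible by one of our primes with $\ell_q=\ell$. If these values have measure at most $\frac12$, we choose uniformly among the others. Otherwise we declare failure and choose uniformly.

Each conditional law is at most twice Haar measure. So the expectation of a non-negative function of $s$ components grows by a factor of at most $2^s$. Failure at $\ell$ requires the sum of the $\alpha_q$ over the wild primes, or over the tame primes, to exceed $\frac14$. Use the first moment for the wild primes and the second for the tame ones. The total probability of failure is
$$\ll\sum_{m>y}2^{\omega(m)}m^{-3}+\sum_{\ell>y}\Big(U_\ell^2+\frac{U_\ell}\ell\Big),\qquad U_\ell:=\sum_{\substack{q\text{ tame}\\\ell_q=\ell}}\frac{2^{\omega(m_q)}}q\ll\frac{\log^3\ell}\ell .$$
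This is $O(y^{-1/2})$, which is less than $c_y/2$ for large $y$. So some choice of exponents avoids any given finite set of primes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{digits}]
At the cost of one digit we may assume that $n\equiv1\pmod b$. We split into classes modulo $b-1$. In each class we choose $k\ge2$, bounded in terms of $b$, so that Proposition \ref{nocover} applies. It remains to control the borrows in the subtraction $n-\sum b^{a_i}$.

Let $\ell$ be a constant, and let $Z_a(n)$ indicate that the digits of $n$ in positions $a,\dots,a+\ell-1$ all vanish. If the $a_i$ are $\ell$-separated and every $Z_{a_i}(n)=0$, then the subtraction alters at most $k\ell$ digits. Exponents which are not separated have probability $O(1/J)$, so they may be dropped from \eqref{lower}.

Let $\lambda_m$ be upper bound sieve weights of level $N^{1/3}$ for the primes in $(z,N^{1/10}]$, with $|\lambda_m|\le1$. Put $u(x):=1_{\Rough}(x)\sum_{m\mid x}\lambda_m$. Then $u\ge1_{\mathcal P}$, and $\kappa:=\sum\lambda_m/m$ satisfies $\kappa VL\le C_0$ with $C_0$ absolute. Define
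$$T_iu(n):=\E_{a_1,\dots,a_k\le J}\ b^\ell Z_{a_i}(n)\,u(n-b^{a_1}-\dots-b^{a_k}).$$
Expand $\|T_iu-\kappa T^k1_{\Rough}\|_2^2$ as in Lemma \ref{typeone}, applying the fundamental lemma separately in each class of $n$ modulo $b^{J+\ell}\ll\sqrt z$. The main term in a class depends only on $n\bmod b$. For $a,a'\ge1$ with $|a-a'|\ge\ell$, the factors $b^\ell Z_a$ and $b^\ell Z_{a'}$ have mean $1$, and they are independent of each other and of $n\bmod b$. The other pairs $a,a'$ have probability $O(1/J)$ and are negligible. So the main terms cancel as before, and the squared norm is $O(e^{-c/\eta}V^2N)+o(N/L^2)$.

Hence the part of $L\,T^k1_{\mathcal P}(n)$ in which some $Z_{a_i}(n)=1$ is at most $kC_0b^{-\ell}\sigma_W(n)$, up to an error whose mean vanishes in the limit taken in \eqref{lower}. Choose $\ell$ with $kC_0b^{-\ell}\le\frac1{10}$. Then \eqref{lower} holds, with $\frac1{10}$ in place of $\frac15$, for the representations that alter at most $k\ell$ digits. Lemma \ref{positive} completes the proof as before.
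\end{proof}

\section{Remarks}

GRH is used only in Lemma \ref{grh}. Some input of this kind is needed for our argument. The frequencies in Corollary \ref{thin} include all $|\theta|\le N^{-\delta}$ for a very small $\delta$, and these measure the distribution of a sequence in almost all intervals of length $N^\delta$.

We obtain a lower bound for the number of representations, and not an asymptotic formula. The loss comes entirely from the set $\mathcal E$ of products of three primes of roughly equal size. For these, the variable $m$ of Step 4 exceeds $N^{1/2}$, and the pairs $(m_1,m_*)$ no longer fill a two-dimensional region.

We have not computed $k$ or $K_b$. By Theorem \ref{main}, finding the least admissible $k\ge2$ in Theorem \ref{powers} is now purely a question about covering congruences.

Our results concern almost all integers. They do not settle the first question of Erd\H{o}s, which is about every integer, or Tao's prediction that in a large base only finitely many primes have no other prime within two digits.

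\appendix
\section{Three auxiliary estimates}

The first estimate follows the approach of Kaczorowski, Perelli and Pintz \cite{kpp}.

\begin{lemma}\label{grh}
Assume GRH. Let $g_1,g_2$ be obtained from a trilinear sequence by multiplying $\alpha$ by functions bounded by $1$. If $1\le r\le z^{2/3}$ and $1\le X\le L^B$, then
$$\sum_{|n|\le X}\Big|\sum_xg_1(x+rn)\overline{g_2(x)}\Big|\ll NL^3X^{3/4}.$$
\end{lemma}

\begin{proof}
Let $g$ be $g_1$ or $g_2$. We first show that, for $s\le z$ and $1\le H\le L^B$,
\begin{equation}\label{variance}
\int_{\|s\theta\|\le1/H}|\hat g(\theta)|^2\,d\theta\ll NL^5/H .
\end{equation}
The support of $g$ is coprime to $s$. By orthogonality of characters, Gallagher's lemma and the Saffari--Vaughan argument \cite{sv}, the left side is
$$\ll\frac s{\phi(s)N}\sum_{\chi\bmod s}\int_{\mathbf R}\Big|\sum_xg(x)\chi(x)x^{it}\Big|^2\min\Big(1,\frac N{sH|t|}\Big)^2dt .$$
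On GRH (see \cite[Ch.~5]{ik}), the factor coming from $\beta$ is
$$\ll\sqrt D\log^2(N(2+|t|))+1_{\chi=\chi_0}D/(1+|t|).$$
For the first term, apply the hybrid mean value theorem \cite[Ch.~9]{ik} to the product of the other two factors. Its mean square, summed over $\chi$ and integrated over $|t|\le t_0$, is $O((st_0+N/D)N/D)$. Summing dyadically over $t_0\ge N/(sH)$ gives $O(NL^5/H)$. For the second term, use $\sum\gamma(n)n^{it}\ll R\min(1,(1+|t|)e^{-\sqrt L})$ and bound the remaining factor trivially. This gives $O(NLe^{-\sqrt L})$, and \eqref{variance} follows.

Let $d\mu:=(|\hat g_1|^2+|\hat g_2|^2)\,d\theta$, a measure of total mass $O(N)$. Given $\theta_0$, choose $1\le j\le\sqrt X$ with $\|j\theta_0\|\le X^{-1/2}$. If $\|r\theta-\theta_0\|\le1/X$, then $\|jr\theta\|\le2X^{-1/2}$. So these $\theta$ have $\mu$-measure $O(NL^5X^{-1/2})$. Using the Fej\'er kernel,
$$\sum_{|n|\le X}\Big|\sum_xg_1(x+rn)\overline{g_2(x)}\Big|^2\ll\iint\frac{X\,d\mu(\theta)\,d\mu(\theta')}{(1+X\|r\theta-r\theta'\|)^2}\ll N^2L^5X^{1/2}.$$
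The lemma follows by Cauchy--Schwarz.
\end{proof}

The second estimate is the Type I argument of Green and Tao \cite{gtmob}, run with the quantitative theory of \cite{leng} and \cite{lss}, whose terminology we use.

\begin{lemma}\label{gowers}
Let $z\le X\le N$, and let $\lambda_e=O(1)$ be supported on rough $e\le X\exp(-\sqrt L)$. Put $f(m):=\sum_e\lambda_e(1_{e\mid m}-1/e)$. Then $\|f1_P\|_{U^{s+1}[X]}\ll_{s,B}L^{-B}$ for all $s,B$ and every progression $P\subset[1,X]$.
\end{lemma}

\begin{proof}
Note that $f=O(1)$ on $[1,X]$. Let $K$ denote a quantity of size $\exp((\log L)^{O(1)})$, which may change from line to line. If the lemma fails, the inverse theorem of Leng, Sah and Sawhney \cite[Theorem 1.2]{lss} gives
\begin{equation}\label{nil}
\Big|\sum_{m\in P}f(m)F(g(m)\Gamma)\Big|\ge X/K
\end{equation}
for a nilsequence of degree at most $s$, dimension $(\log L)^{O(1)}$, and complexity and Lipschitz norm at most $K$. We rule out \eqref{nil}, for all $P$ and all such $K$, by induction on the step $t$ of the nilpotent group $G$.

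If $t=0$, then $F$ is constant. The common difference of $P$ is at most $K$, so it is coprime to every $e$. Hence $\sum_Pf\ll X\exp(-\sqrt L)$, which contradicts \eqref{nil}.

Let $t\ge1$. Approximating $1_P$ by a Fourier series and absorbing a linear phase into the nilsequence, we may take $P=[1,X]$. By vertical Fourier expansion, we may assume that $F$ has a frequency $\xi$ of size at most $K$ on the last term $G_{(t)}$ of the lower central series. If $\xi=0$, we pass to $G/G_{(t)}$ and use induction.

Otherwise, by the definition of $f$, there is an $E\le X\exp(-\sqrt L)$ (possibly $E=1$) such that
$$|\E_{n\le X/e}F(g(en)\Gamma)|\ge1/K$$
for at least $E/K$ integers $e\in[E,2E)$. For each of them, the main theorem of \cite{leng} supplies at most $\dim G$ horizontal characters $\eta_i$ of size at most $K$, with $\|\eta_i\circ g(e\,\cdot)\|_{C^\infty[X/e]}\le K$. It also shows that $\xi$ vanishes on $G'_{(t)}$, where $G':=\bigcap\ker\eta_i$. By pigeonholing, we may take the same characters for all these $e$.

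Write $\eta_i\circ g(m)=\sum_j\theta_{ij}m^j$. Then $\|s!\,e^j\theta_{ij}\|\le K(E/X)^j$ for $1\le j\le s$ and at least $E/K$ values of $e$. As in \cite[\S3]{gtmob}, sums of boundedly many of the powers $e^j$ take at least $E^j/K$ values. Vinogradov's lemma then gives a single $q\le K$ with $\|q\theta_{ij}\|\le KX^{-j}$ for all $i$ and $j\ge1$.

The factorisation lemma \cite[Appendix A]{leng} now writes $g$ as the product of a $(K,X)$-smooth sequence, a polynomial sequence in $G'$, and a $K$-rational sequence. Split $[1,X]$ into at most $K$ progressions on which the first factor is nearly constant and the last is constant modulo $\Gamma$. On one of them, \eqref{nil} holds with a nilsequence on $G'$ that is invariant under $G'_{(t)}$. This nilsequence has step at most $t-1$, which completes the induction.
\end{proof}

\begin{lemma}\label{random}
Let $\mathcal V$ be a finite set and $\mathsf G$ a finite abelian group. For $v,v'\in\mathcal V$, let $k_{vv'}:\mathsf G\to\mathbf C$ be bounded by $\epsilon$, with $k_{vv}=0$. Suppose that all row and column sums of $(\E|k_{vv'}|^2)$ are at most $\epsilon^2$, and that those of $(|\hat k_{vv'}(\chi)|)$ are at most $\epsilon$ for each $\chi$. Let $\tilde A(v,v'):=k_{vv'}(t_v/t_{v'})$, where the $t_v$ are independent and uniform in $\mathsf G$. Then $\E\tr(\tilde A\tilde A^*)^p\ll_p|\mathcal V|\epsilon^{2p}$ for every integer $p\ge2$.
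\end{lemma}

\begin{proof}
We use the noncommutative Rosenthal inequality of Junge and Xu, in the form \cite[Corollary 7.4]{mackey}. For independent random vectors $x_i$, it gives
$$\E\tr\Big(\sum_ix_ix_i^*\Big)^p\ll_p\tr\Big(\sum_i\E x_ix_i^*\Big)^p+\sum_i\E\|x_i\|^{2p}.$$
The matrix $\tilde A$ is four times the average of its restrictions to $\mathcal S\times\mathcal S^c$, over all $\mathcal S\subset\mathcal V$. By convexity it suffices to treat one such restriction.

Given the column labels, its rows are independent. Given its own label, the squared norm of a row is a sum of independent terms in $[0,\epsilon^2]$ with total mean at most $\epsilon^2$. So its $p$th moment is $O_p(\epsilon^{2p})$. By the inequality, it remains to bound the expected trace of the $p$th power of the Gram matrix of the vectors
$$x_{v'}:=\big(k_{vv'}(t/t_{v'})\big)_{v\in\mathcal S,\,t\in\mathsf G}\in\ell^2(\mathcal S)\otimes L^2(\mathsf G).$$
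These vectors are independent and have norm at most $\epsilon$. Also $\sum\E x_{v'}x_{v'}^*=\mathcal K\mathcal K^*$, where $\mathcal K$ is unitarily equivalent to the direct sum over $\chi$ of the matrices $(\hat k_{vv'}(\chi))$ on $\mathcal S\times\mathcal S^c$. Schur's test gives $\|\mathcal K\|\le\epsilon$, and $\tr\mathcal K\mathcal K^*\le|\mathcal V|\epsilon^2$. A second application of the inequality finishes the proof.
\end{proof}

\end{document}
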